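# Soliton resolution for the Schrödinger equation coupled to a nonlinear oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy solution of the one-dimensional Schrödinger equation with a point nonlinearity that stays bounded in $H^1$ splits asymptotically into one solitary wave and a free wave. The nonlinearity may be any polynomial, entire function or finite sum of powers, except the focusing mass-critical one. We deduce asymptotic stability under $H^1$ perturbations in the whole range $sa'(s)<a(s)$, with no Fermi golden rule assumption. A breather shows that the resolution theorem fails for some $C^\infty$ nonlinearities.

## 1. Introduction

Let $a\in C([0,\infty);\mathbb R)$ and $\mathcal A(s)=\int_0^sa$. We study
$$i\psi_t=-\psi_{xx}-\delta_0(x)F(\psi(0,t)),\qquad F(z)=a(|z|^2)z,\qquad x\in\mathbb R.\tag{1}$$
A *solution* is a bounded continuous map $\psi:[0,\infty)\to H^1$ that satisfies (1) and conserves
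$$M=\|\psi\|_2^2,\qquad E=\|\psi_x\|_2^2-\mathcal A(|\psi(0,t)|^2).$$
If $a\in C^1$ and $\mathcal A(s)\le C(1+s)$, which are the standing assumptions of [1, 2], every $\psi_0\in H^1$ generates a unique solution [3]. Negative times are treated by conjugation.

For $s>0$ with $a(s)>0$ there is a solitary wave $e^{i\omega(s)t}\Phi_s$. We write
$$\Phi_s(x)=\sqrt s\,e^{-a(s)|x|/2},\qquad \omega(s)=\frac{a(s)^2}4,\qquad \kappa(s)=\frac{sa'(s)}{a(s)},\qquad \Phi_0=0 .$$
The wave is linearly unstable if $\kappa>1$. If $2^{-1/2}<\kappa<1$, it has an internal mode of frequency $\mu=2\omega\kappa\sqrt{1-\kappa^2}$ [1, 2].

### Previous results

- Buslaev, Komech, Kopylova and Stuart [1] proved asymptotic stability for $\kappa<2^{-1/2}$, $\kappa\ne0$, under perturbations small in $H^1$ and in a weighted $L^1$ space. They stated as an open problem the soliton asymptotics of *every* finite-energy solution. They also proposed extending stability to all $\kappa<1$.
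- Komech, Kopylova and Stuart [2] treated $2^{-1/2}<\kappa<\cos(\pi/12)$, that is, $2\mu>\omega$. They assume a Fermi golden rule, an internal-mode amplitude $O(\epsilon^{1/2})$, and a continuous component $O(\epsilon^{3/2})$ in weighted $L^1$.
- Scattering with no solitary wave is known below the ground state for supercritical powers [4], and for the defocusing cubic nonlinearity [5].
- For the Klein–Gordon analogue with polynomial nonlinearity, Komech and Komech [6] proved attraction to the set of solitary waves in local norms. Their Titchmarsh argument needs compact time spectrum, as does Comech's rigidity theorem [7]. For (1) the spectral gap is a half-line.

To my knowledge, [1, 2] are still the best results on convergence to solitary waves for (1).

### New results

A *model function* is either a function meromorphic in $\mathbb C$ and finite at $0$, or a finite sum $\sum c_js^{\sigma_j}$ with real $\sigma_j\ge0$. Call $a$ *admissible* if it agrees with a model function on every open interval on which it is real-analytic. Polynomials, entire functions, rational functions, sums of powers and piecewise polynomials are admissible. So are nowhere analytic functions, and hence Baire-generic smooth functions.

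The resonant values of $\kappa$ form the closed countable set
$$\mathcal R=\{1\}\cup\{\kappa\in[2^{-1/2},1):\ 2n\kappa\sqrt{1-\kappa^2}=1\text{ for some }n\in\mathbb N\}.$$

**Theorem A (soliton resolution).** *Let $a$ be admissible, and suppose $a(s)/s$ is not a positive constant on any interval. For every solution there are $s_+\ge0$, $\phi_+\in H^1$ and a real function $\theta$ such that*
$$\psi(t)=e^{i\theta(t)}\Phi_{s_+}+e^{it\Delta}\phi_++r(t),\qquad \|r_x(t)\|_2+\|r(t)\|_\infty\to0\quad(t\to\infty).\tag{2}$$
*If $s_+>0$, then $a(s_+)>0$ and $\theta'(t)\to\omega(s_+)$. If moreover $a$ agrees with a model function near $s_+$ and $\kappa(s_+)\notin\mathcal R$, then $\|r(t)\|_{H^1}\to0$.*

In particular, (2) holds for all $H^1$ data and every polynomial or entire $a$ satisfying the standing assumptions of [1, 2].

**Theorem B (asymptotic stability in the energy space).** *Let $s_0>0$ and $a(s_0)>0$. Let $a$ be $C^1$ near $s_0$, with $\kappa(s_0)<1$. Assume one of the following:*

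1. *$a$ is admissible;*
2. *$a$ agrees with a model function near $s_0$, and $\kappa(s_0)\notin\mathcal R$;*
3. *$a$ is $C^2$ near $s_0$, and $\kappa(s_0)<2^{-1/2}$;*
4. *$a$ is $C^3$ near $s_0$, and the spectral condition and golden rule of [2] hold.*

*Then every solution with $\|\psi_0-\Phi_{s_0}\|_{H^1}$ small enough satisfies (2), and $s_+\to s_0$ as this norm tends to $0$. In cases 2–4, $\|r(t)\|_{H^1}\to0$.*

**Theorem C.** *For some $a\in C_c^\infty(0,\infty)$, equation (1) has a time-periodic solution with $|\psi(0,t)|$ nonconstant. Thus admissibility cannot be dropped from Theorem A.*

Case 1 of Theorem B includes the threshold resonance $\kappa=2^{-1/2}$ and arbitrarily slow internal modes. Cases 3 and 4 remove the weights and the preparation of the data in [1, 2].

For these general data we do not obtain the decay rates or the phase expansions of [1, 2]. We also do not claim $\|r\|_2\to0$ outside the cases stated.

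The main new step is a Liouville theorem for non-radiating solutions (Section 3), proved by continuation to complex time. The same argument shows that a golden rule of some finite order holds automatically (Section 4). The use of limit trajectories and their time spectrum follows [6]. Extracting the radiation as a weak limit follows Tao [8].

**Notation.** We write $\hat v(\xi)=\int e^{-ix\xi}v\,dx$, $\tilde v(\nu)=\int e^{-it\nu}v\,dt$, $D=-i\partial_t$ and $\langle t\rangle=1+|t|$. The *spectrum* of $v(t)$ is $\operatorname{supp}\tilde v$.

## 2. Radiation and limit traces

Let $q_0(t)=(e^{it\Delta}\psi_0)(0)$. Set $q(t)=\psi(0,t)$ for $t\ge0$ and $q=q_0$ for $t<0$. Put $f=1_{[0,\infty)}F(q)$ and $f_T=1_{[0,T]}f$. The function $q$ is bounded and uniformly continuous, because $\psi$ is bounded in $H^1$ and Lipschitz in $H^{-1}$. Duhamel's formula reads
$$e^{iT\xi^2}\hat\psi(\xi,T)=\hat\psi_0(\xi)+i\tilde f_T(-\xi^2).\tag{3}$$

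Let $X\subset H^{1/4}(\mathbb R)$ be the Hilbert space of $v\in L^2$ with spectrum in $(-\infty,0]$ and
$$\|v\|_X^2=\int(|\nu|^{1/2}+|\nu|^{-1/2})|\tilde v|^2d\nu=\int(1+\xi^2)|\tilde v(-\xi^2)|^2d\xi<\infty .$$

Define $\ell(\nu)=2\sqrt\nu$ for $\nu\ge0$ and $\ell(\nu)=-2i\sqrt{|\nu|}$ for $\nu<0$. The kernel of $\ell(D)$ is a distribution supported in $t\ge0$ and equal to $ct^{-3/2}$ for $t>0$. So $\ell(D)$ maps bounded functions to distributions, continuously under bounded pointwise convergence.

We have $q=q_0+J*f$, where $J=i(4\pi it)^{-1/2}1_{t>0}$ and $\tilde J=1/\ell$. The functions $J*f_T$ are uniformly bounded, since for $t\ge T$ the sum $q_0+J*f_T$ is the trace of $e^{i(t-T)\Delta}\psi(T)$. Letting $T\to\infty$ in $\ell(D)(J*f_T)=f_T$ gives
$$\ell(D)q=f+e_0,\qquad e_0=\ell(D)q_0 .\tag{4}$$
Since $|\tilde e_0(-\xi^2)|=|\hat\psi_0(\xi)+\hat\psi_0(-\xi)|$, we have $e_0\in X$ and $q_0\in\dot H^{1/4}\subset L^4$.

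Let $P_y$ be the Poisson kernel. For $v\in L^2+L^\infty$ define
$$\widehat{\mathcal B_tv}(\xi)=\big[(|D|+\xi^2)^{-1}v\big](t)=\int_0^\infty e^{-y\xi^2}(P_y*v)(t)\,dy .$$
For bounded $v$, this is at most $\xi^{-2}\|v\|_\infty$ in modulus.

**Lemma 2.1.** *There are $\phi_+\in H^1$ and $f^-\in X$ such that $f-f^-$ has spectrum in $[0,\infty)$, the function $\psi(t)-e^{it\Delta}\phi_+$ is even, and*
$$\psi(t)=e^{it\Delta}\phi_++\mathcal B_tf+o_{H^1}(1).\tag{5}$$

*Proof.* For $v\in L^2$ put
$$\widehat{\mathcal D_tv}(\xi)=-i\int_0^\infty e^{i\tau\xi^2}v(t+\tau)\,d\tau=\frac1{2\pi}\int\frac{e^{it\nu}\tilde v(\nu)}{\nu+\xi^2+i0}\,d\nu .$$
If $v$ has spectrum in $[0,\infty)$, then $\mathcal D_tv=\mathcal B_tv$.

The Hilbert transform is bounded on $L^2(|\nu|^{\pm1/2}d\nu)$. Hence $\mathcal D_t,\mathcal B_t:X\to H^1$ are bounded uniformly in $t$. If $\tilde v\in C_c^\infty(-\infty,0)$, integration by parts bounds both Fourier transforms by $C/(t(1+\xi^2))$. So both operators tend strongly to $0$ on $X$ as $t\to+\infty$.

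Let $f_T^-$ be the negative-frequency part of $f_T$. By (3), it is bounded in $X$, and for $0\le t\le T$,
$$\psi(t)-e^{i(t-T)\Delta}\psi(T)=\mathcal D_tf_T=\mathcal B_tf_T+(\mathcal D_t-\mathcal B_t)f_T^- .$$
Choose $T_n\to\infty$ with $e^{-iT_n\Delta}\psi(T_n)\rightharpoonup\phi_+$ in $H^1$ and $f^-_{T_n}\rightharpoonup f^-$ in $X$. Then $f-f^-$ has spectrum in $[0,\infty)$. Taking weak limits on each set $|\xi|>c>0$ gives
$$\psi(t)-e^{it\Delta}\phi_+=\mathcal B_tf+(\mathcal D_t-\mathcal B_t)f^-.\qquad\blacksquare$$

A *limit trace* is a locally uniform limit $Q$ of $q(t_n+\cdot)$ with $t_n\to\infty$. Every sequence $t_n\to\infty$ has a subsequence that produces one. Put $G=F(Q)$.

**Lemma 2.2.** *$Q$ and $G$ extend to bounded holomorphic functions in $\mathbb C_+$, continuous up to $\mathbb R$. They satisfy $\ell(D)Q=G$ on $\mathbb R$ and*
$$Q(t)=\int_0^\infty(4\pi y)^{-1/2}G(t+iy)\,dy,\qquad \operatorname{Im}t\ge0,\tag{6}$$
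*where the integral is improper. Moreover, for real $t$, $\mathcal B_{t_n+t}f\to\Psi(t)$ in $\dot H^1\cap L^\infty$, where*
$$\hat\Psi(\xi,t)=\int_0^\infty e^{-y\xi^2}G(t+iy)\,dy .$$

*Proof.* The translates of $f^-$ and $e_0$ tend weakly to $0$. So $G$ has spectrum in $[0,\infty)$, its Poisson extension is holomorphic, and (4) gives $\ell(D)Q=G$.

By (5), $\mathcal B_tf$ is bounded in $L^2$. Frequencies $|\xi|<c$ therefore contribute uniformly little to its $\dot H^1\cap L^\infty$ norm when $c$ is small. For $|\xi|>c$, dominated convergence applies. This proves convergence to $\Psi(t)$, and shows $\|\Psi(t)\|_2\le C$ for real $t$. Since $\|e^{it\Delta}\phi_+\|_\infty\to0$, we get $Q(t)=\frac1{2\pi}\int\hat\Psi(\xi,t)\,d\xi$.

For $\xi\ne0$, $\hat\Psi(\xi,\cdot)$ is the Poisson integral of its boundary values. So the $L^2$ bound persists in $\mathbb C_+$. The integral for $Q$ thus converges uniformly there and defines the extension. Finally, integrate in $\xi$ the identity
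$$\hat\Psi(\xi,t)=\int_0^Re^{-y\xi^2}G(t+iy)\,dy+e^{-R\xi^2}\hat\Psi(\xi,t+iR).$$
The last term contributes $O(R^{-1/4})$, which proves (6). $\blacksquare$

Call $Q$ *solitary* if $Q=0$, or if $Q=ce^{i\omega(|c|^2)t}$ with $a(|c|^2)>0$.

**Lemma 2.3.** *Suppose every limit trace is solitary. Suppose also that $a(s)/s$ is not a positive constant on any interval of limit points of $|q(t)|^2$. Then (2) holds. If $s_+>0$, then $a(s_+)>0$ and $\theta'\to\omega(s_+)$.*

*Proof.* If $Q(0)=\sqrt s\,e^{i\vartheta}$, the formula for $\hat\Psi$ gives $\Psi(0)=e^{i\vartheta}\Phi_s$. The free wave tends weakly to $0$, so (5) and conservation of energy give
$$E=\|\phi_+'\|_2^2+\tfrac12sa(s)-\mathcal A(s).$$
The limit points $s$ of $|q(t)|^2$ form an interval. On its interior this identity would force $a\in C^1$ and $sa'=a>0$, which is excluded. Hence $|q|^2\to s_+$, and (2) holds with $\theta=\arg q$ (with any $\theta$ if $s_+=0$).

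If $s_+>0$, a continuous argument satisfies $\theta(t+\tau)-\theta(t)\to\omega(s_+)\tau$ locally uniformly in $\tau$. Replace $\theta$ by its average over $[t-\frac12,t+\frac12]$. $\blacksquare$

## 3. The Liouville theorem

**Theorem 3.1.** *If $a$ is admissible, every limit trace is solitary.*

We show that the potential $V=G/Q$ is meromorphic in $\mathbb C$, then that it has no poles, and then that it is constant.

### 3.1. Reflection across the real axis

The next lemma holds for every continuous $a$. Its second half is a strong unique continuation argument. Compare Fall–Felli [9] and Rüland [10] for the fractional Laplacian.

**Lemma 3.2.** *If $Q\not\equiv0$ is a limit trace, then $V=G/Q$ extends meromorphically to $\mathbb C$. It has no real poles, and $V(\bar t)=\overline{V(t)}$.*

*Proof.* It suffices to reflect $V$ near an arbitrary real point, which we take to be $0$. All bounds below are for small $t\in\overline{\mathbb C_+}$. We use two facts.

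(i) *If $Q=O(|t|^\beta)$ with $\beta\ge0$, then $G=O(|t|^\beta)$.* Indeed, $|G|\le C|Q|\le C'|t|^\beta$ on $\mathbb R$. The function $\log|G|$ is at most the Poisson integral of its boundary values, and $\log|t|$ is its own Poisson integral.

(ii) *If $G=O(|t|^\alpha)$ with $\alpha\in\{-\frac14,\frac14,\frac34,\dots\}$, then $Q=p+O(|t|^{\alpha+1/2})$ for a polynomial $p$ of degree less than $\alpha+\frac12$.* In (6), the part $y>1$ is holomorphic near $0$, because $|G'(t)|\le C/\operatorname{Im}t$. The part $y<2|t|$ is $O(|t|^{\alpha+1/2})$. For $2|t|<y<1$, put $n=\lceil\alpha+\frac12\rceil$. Cauchy's estimates give
$$G(t+iy)=\sum_{j<n}\frac{G^{(j)}(iy)}{j!}t^j+O(|t|^ny^{\alpha-n}),\qquad |G^{(j)}(iy)|\lesssim y^{\alpha-j}.$$
The remainder contributes $O(|t|^{\alpha+1/2})$. Extending the integrals of the Taylor terms down to $y=0$ costs the same amount. This proves (ii).

Starting from $\alpha=-\frac14$, apply (ii) and (i) alternately. If some $p\ne0$ occurs, then $Q=ct^j(1+o(1))$ with $c\ne0$, and $G=O(|t|^j)$. So $V$ is bounded in a half-disc and real on the punctured diameter. Schwarz reflection and removal of the singularity finish the proof in this case.

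Otherwise $Q$ and $G$ vanish to infinite order at $0$. We show that this forces $Q\equiv0$. Put $u(y)=Q(iy)$ and $v(y)=G(iy)$. Then $|v'(y)|\lesssim\min(1,1/y)$, and (6) gives
$$u'(y)=\int_y^\infty(4\pi(\zeta-y))^{-1/2}v'(\zeta)\,d\zeta .$$
Let $\mathcal Mu(z)=\int_0^\infty u(y)y^{z-1}dy$. For $-1<\operatorname{Re}z<-\frac12$, multiply by $y^z$, integrate, and use the beta integral. After integration by parts this yields
$$\mathcal Mv(z+\tfrac12)=2\frac{\Gamma(z+\frac12)}{\Gamma(z)}\mathcal Mu(z)=2\tan(\pi z)\frac{\Gamma(1-z)}{\Gamma(\frac12-z)}\mathcal Mu(z).$$
The identity extends analytically to $\operatorname{Re}z<-\frac12$.

Take $\operatorname{Re}z=-k-\frac14$ with $k\in\mathbb N$. On this line $|\tan\pi z|=1$, and
$$\left|\frac{\Gamma(\frac12-z)}{\Gamma(1-z)}\right|\le\pi^{-1/2}\,\mathrm B(k+\tfrac34,\tfrac12)\lesssim k^{-1/2}.$$
Rotating the ray of integration to the positive real axis gives $\mathcal MQ(z)=i^z\mathcal Mu(z)$ and $\mathcal MG(z+\frac12)=i^{z+1/2}\mathcal Mv(z+\frac12)$. The two prefactors have equal modulus. Plancherel's theorem now gives
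$$k\int_0^\infty|Q|^2t^{-2k-3/2}dt\le C\int_0^\infty|G|^2t^{-2k-1/2}dt\le C'\int_0^\infty|Q|^2t^{-2k-1/2}dt,$$
with $C'$ independent of $k$. For large $k$ it follows that $(k-C')\int_0^1|Q|^2\le C'\|Q\|_\infty^2$. So $Q=0$ on $(0,1)$, and hence $Q\equiv0$. $\blacksquare$

### 3.2. Continuation of the trace

In this subsection $Q,G$ are any bounded holomorphic functions in $\mathbb C_+$ that satisfy (6), and $G=VQ$ with $V$ meromorphic in $\mathbb C$. Fix $t_1\in\mathbb C_+$. In the half-plane $\Pi=\{\operatorname{Im}t<\operatorname{Im}t_1\}$ define
$$Kv(t)=i\int_{[t_1,t]}\frac{v(\zeta)\,d\zeta}{\sqrt{4\pi i(t-\zeta)}},\qquad h(t)=\int_0^\infty\frac{G(t_1+iy)\,dy}{\sqrt{4\pi(y+i(t-t_1))}} .$$
The integral for $h(t)-Q(t_1)$ converges absolutely. So $h$ is holomorphic in $\Pi$ and bounded on bounded sets. Shifting the contour in (6) gives, in $\Pi\cap\mathbb C_+$,
$$Q=h+K(VQ).\tag{7}$$

Let $\Omega\subset\Pi$ be bounded, open and convex, with $t_1\in\partial\Omega$, and suppose $V$ is bounded on $\Omega$. On bounded holomorphic functions in $\Omega$ we have $\|(KV)^n\|\le C^n/\Gamma(1+n/2)$. So (7) has a unique bounded holomorphic solution in $\Omega$. By uniqueness in $\Omega\cap\mathbb C_+$, it continues $Q$. Since $K^2v=\frac i4\int_{t_1}^tv$, we also have
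$$VQ=-4i\,\frac d{dt}K(Q-h).\tag{8}$$

**Lemma 3.3 (no first pole).** *Let $t_0\in\Pi$ be a pole of $V$, and the only one on $[t_1,t_0]$. Let $t_2\in(t_1,t_0)$, and let $P$ be holomorphic near $[t_2,t_0]$ with $P(t_0)=0$. Then no model function $g$ satisfies $g(QP)=V$ near $t_2$.*

For a sum of powers, the identity is understood with $QP\ne0$ at $t_2$ and a fixed branch of $\log(QP)$.

*Proof.* Suppose such a $g$ exists. Since $V$ is nonconstant, $g$ is nonconstant and $P\not\equiv0$. Let $\Omega_\epsilon$ be the open rhombus with diagonal $[t_1,t_0]$ and half-angle $\epsilon$ at these two vertices. For small $\epsilon$, $Q$ continues to $\Omega_\epsilon$ and is bounded away from the vertex $t_0$. Put $S=QP$.

*Step 1: $S$ grows at most polynomially at $t_0$.*

Suppose $g$ is meromorphic. Then $g(S)=V$ persists up to $t_0$. In a local coordinate at $t_0$, $V$ is a negative power. So $V$ is injective on the tip of $\Omega_\epsilon$ when $\epsilon$ is small, and therefore $S$ is injective there too. A map $t\mapsto(c(t-t_0))^{\pi/2\epsilon}$ sends the tip onto a half-disc. This half-disc contains a disc tangent to its diameter at $0$. By Koebe's growth theorem, a univalent function on a disc is $O(\mathrm{dist}^{-2})$, where dist is the distance to the boundary. Hence $|S|\lesssim|t-t_0|^{-\pi/\epsilon}$ near $t_0$ in $\Omega_{\epsilon/2}$.

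Suppose instead that $g=\sum c_js^{\sigma_j}$, with top exponent $\sigma>0$. Continue the identity along paths that avoid the zeros of $S$. Wherever $S\ne0$, we get $V=\sum c_je^{\sigma_j\log S}$ for some value of the logarithm. Hence $|S|\lesssim(1+|V|)^{1/\sigma}$.

*Step 2: polynomial growth improves itself.*

The zero of $P$ has finite order. So $|Q|\lesssim|t-t_0|^{-\gamma}$ in some $\Omega_\epsilon$, and we may take $\gamma\in\frac34+\frac12\mathbb N$. For $t\in\Omega_\epsilon$ and $\zeta\in[t_1,t]$ we have $|\zeta-t_0|\gtrsim|\zeta-t|+|t-t_0|$. Since $\gamma>\frac12$, this gives
$$|K(Q-h)(t)|\lesssim|t-t_0|^{1/2-\gamma}.$$
By (8) and Cauchy's estimate, $|VQ|\lesssim|t-t_0|^{-1/2-\gamma}$ near $t_0$ in $\Omega_{\epsilon/2}$. But $|V|\gtrsim|t-t_0|^{-1}$ there. So $|Q|\lesssim|t-t_0|^{-(\gamma-1/2)}$ in $\Omega_{\epsilon/2}$.

After finitely many steps we reach $\gamma=\frac34$. Since $P(t_0)=0$, we get $S\to0$ along the segment. Then $V=g(S)$ stays bounded, which contradicts the pole. $\blacksquare$

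### 3.3. Proof of Theorem 3.1

Let $Q\not\equiv0$. Then $G\not\equiv0$ by (6). By Lemma 3.2 and (7), with $t_1$ just above any real point, $Q$ and $G$ continue holomorphically across $\mathbb R$. On $\mathbb R$ we have $V=a(|Q|^2)$.

We claim that $V$ is constant. This is clear if $|Q|$ is constant on $\mathbb R$. Otherwise choose a real $t_2$ with $(|Q|^2)'(t_2)\ne0$. Both $V$ and $|Q|^2$ are real-analytic, so $a$ is real-analytic near $|Q(t_2)|^2>0$. There it equals a model function $g$.

Put $P(t)=\overline{Q(\bar t)}$, which is holomorphic near the closed lower half-plane. Then $g(QP)=V$ near $t_2$. Also $V(t)P(t)=\overline{G(\bar t)}$, so $P$ vanishes at each pole of $V$ in the lower half-plane.

If there were such a pole, we could join it to $t_2$, prolong the segment slightly to a point $t_1\in\mathbb C_+$, and take the first pole $t_0$ on it. This contradicts Lemma 3.3. By symmetry, $V$ is entire.

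Now use the canonical factorization in $H^\infty(\mathbb C_+)$ [11, Ch. II].

- Since $Q$ and $G$ continue across $\mathbb R$, their singular inner factors are $e^{i\alpha t}$ and $e^{i\beta t}$.
- The spectrum of $G=\ell(D)Q$ lies in that of $Q$, hence in $[\alpha,\infty)$. So $\beta\ge\alpha$.
- The Blaschke factor of $Q$ divides that of $G$, because $V$ has no poles.
- The quotient of the outer factors is outer, with bounded boundary modulus $|V|$.

Thus $V$ is bounded in $\mathbb C_+$, and by symmetry in $\mathbb C$. So it is constant.

The equation $(\ell(D)-V)Q=0$ now gives $Q=c_0+ce^{i\omega t}$ with $\omega>0$. Then $G=2\sqrt\omega\,ce^{i\omega t}$, and (6) forces $c_0=0$. Finally $a(|c|^2)=2\sqrt\omega$. $\blacksquare$

Theorem 3.1 and Lemma 2.3 prove Theorem A, apart from its last sentence.

## 4. A golden rule of finite order

Fix $s>0$ with $a(s)>0$. Substitute $q=\sqrt s\,e^{i\omega t}(1+u)$ in $\ell(D)q=F(q)$. The linear part, acting on $(u,\bar u)$, has symbol
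$$L_s(\nu)=\begin{pmatrix}\ell(\omega+\nu)-a-sa'&-sa'\\-sa'&\overline{\ell(\omega-\nu)}-a-sa'\end{pmatrix},$$
where $a,a'$ are evaluated at $s$. Put $\sigma(\nu)=\big(\ell(\omega+\nu)+\overline{\ell(\omega-\nu)}\big)/a$. The squares of its two summands add up to $2$, so
$$\det L_s=\tfrac12a^2(\sigma-2)(\sigma-2\kappa).$$
As $|\nu|$ goes from $0$ to $\omega$, $\sigma$ decreases from $2$ to $\sqrt2$. For $|\nu|>\omega$ it is not real. So for $\kappa\notin\{2^{-1/2},1\}$, the real zeros of $\det L_s$ are a double zero at $0$ and, when $2^{-1/2}<\kappa<1$, simple zeros at $\pm\mu$.

In the latter case define formal series $A(w)=\sum A_nw^n$ and $B(w)=\sum B_nw^n$ by $A_0=B_0=A_1=1$ and
$$\ell(\omega-n\mu)A_n=[a(sAB)A]_n,\qquad \ell(\omega+n\mu)B_n=[a(sAB)B]_n.\tag{9}$$
Here $[\cdot]_n$ is the coefficient of $w^n$, and $a$ is replaced by its Taylor expansion at $s$. For $n=1$, (9) says that the real vector $(1,B_1)$ spans $\ker L_s(-\mu)$. For $n\ge2$ it expresses $L_s(-n\mu)(A_n,B_n)^T$ through lower coefficients. It therefore determines $(A_n,B_n)$ when $a\in C^n$.

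**Definition.** The point $s$ is *nondegenerate of order $N$* if $\kappa(s)\notin\mathcal R$, $a$ is $C^{N+1}$ near $s$, and one of the following holds:

- **(I)** $\kappa\notin[2^{-1/2},1]$ and $N=1$. In this case we set $\mu=0$.
- **(II)** $2^{-1/2}<\kappa<1$, $N\mu>\omega$ and $A_N\ne0$.

For $N=2$, condition (II) is the hypothesis of [2]. To see this, write the second-order system as $L_s(-2\mu)(A_2,B_2)^T=(n_1,n_2)^T$, and put $b=\sqrt{1+2\mu/\omega}-1-\kappa$. By Cramer's rule, $A_2\ne0$ if and only if $bn_1+\kappa n_2\ne0$. In the notation of [2, Appendix E], with $v_\pm=(1,\pm i)$, the vectors $E_2[u,u]$ and $\tau_+(2i\mu)|_{x=0}$ are nonzero multiples of $(n_1v_++n_2v_-)\delta_0$ and $bv_++\kappa v_-$. Their pairing is the golden rule coefficient of [2], and it is a nonzero multiple of $bn_1+\kappa n_2$.

**Lemma 4.1.** *If $a$ agrees with a model function near $s$ and $\kappa(s)\notin\mathcal R$, then $s$ is nondegenerate of some order.*

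*Proof.* Suppose not. Then $2^{-1/2}<\kappa<1$, and $A$ is a polynomial of degree $d$ with $1\le d<\omega/\mu$. By (9), the series $W=a(sAB)$ is the rational function
$$W(w)=\frac{\sum_n\ell(\omega-n\mu)A_nw^n}{A(w)} .$$
Its values $W(0)=\ell(\omega)$ and $W(\infty)=\ell(\omega-d\mu)$ are finite and distinct. So it has a pole. Let $w_0$ be a pole of least modulus. Then $A(w_0)=0$.

The second equation in (9) reads
$$(\ell(\omega+n\mu)-\ell(\omega))B_n=\sum_{j=1}^nW_jB_{n-j}.$$
The factor on the left is at least some $c>0$ for $n\ge1$. So $B$ is majorized by $(1-c^{-1}\sum_{j\ge1}|W_j|w^j)^{-1}$ and converges near $0$.

Put $w=\epsilon e^{i\mu t}$ with $\epsilon$ small, and set
$$Q=e^{i\omega t}B(w),\qquad P=se^{-i\omega t}A(w),\qquad V=W(w),\qquad G=VQ.$$
By (9), identity (6) holds term by term. Also $a(QP)=V$ in $\mathbb C_+$. Apply Lemma 3.3 on a vertical segment ending at a point $t_0$ with $\epsilon e^{i\mu t_0}=w_0$, taking $t_2\in\mathbb C_+$. This is a contradiction. $\blacksquare$

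## 5. Convergence in $H^1$ near a nondegenerate wave

We measure the local deviation from a solitary wave by
$$m(\tau)=\sup_{0\le t\le1}\big|q(\tau+t)-q(\tau)e^{i\omega(|q(\tau)|^2)t}\big| .$$

**Proposition 5.1.** *Let $s_0$ be nondegenerate of order $N$, and let $\Lambda>0$. There is $\delta>0$ with the following property. Suppose a solution satisfies $\sup_t\|\psi(t)\|_{H^1}\le\Lambda$ and, for some $T\ge0$,*
$$\big||q(\tau)|^2-s_0\big|+m(\tau)\le\delta\qquad(\tau\ge T).$$
*Then (2) holds and $\|r(t)\|_{H^1}\to0$.*

Admissibility is not assumed here. In the proof, $C$ and implicit constants depend only on $a,s_0,N,\Lambda$. Constants $C_\psi$ may also depend on the solution and on $T$.

### Step 1: smoothing the symbol

Since $\kappa(s_0)\notin\mathcal R$, we can choose $\chi\in C_c^\infty(-\omega(s_0)/2,\omega(s_0)/2)$, equal to $1$ near $0$, whose support misses $\omega(s)+\mu(s)\mathbb Z$ for all $s$ near $s_0$. Put
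$$p=\chi(D)q,\qquad k(\nu)=\ell(\nu)\chi(\nu/\eta),\qquad e=e_0-1_{t<0}F(q).$$
For small $\eta$, equation (4) becomes
$$(\ell-k)(D)q=F(q)+e-k(D)p .$$

From now on $L_s$ denotes the matrix of Section 4 with $\ell$ replaced by the smooth symbol $\ell-k$. The change is $O(\eta^{1/2})$ and is supported near $\nu=\pm\omega$. For small $\eta$ it affects neither the real zeros of the determinant nor the recursion (9). The symbol
$$H_s(\nu)=\chi(\nu)L_s(\nu-\omega(s))^{-1}$$
is smooth, and bounded uniformly in small $\eta$. We fix $\eta$ so that its upper left entry satisfies $\sup|H^{11}_{s_0}k|\le\frac14$. The number $\delta$ is chosen afterwards.

### Step 2: freezing the parameters

For $\tau\ge T$ put $s=|q(\tau)|^2$, and evaluate $\omega,\mu,\kappa$ at $s$. Define $u$ by
$$q(\tau+t)=q(\tau)e^{i\omega t}(1+u(t)),\qquad t\in\mathbb R .$$
Then $U=(u,\bar u)$ solves
$$L_s(D)U=\mathcal N(U)+(b,\bar b),\qquad b(t)=\frac{e^{-i\omega t}}{q(\tau)}\big(e-k(D)p\big)(\tau+t).\tag{10}$$
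Here $\mathcal N(U)=\mathcal N_N(U)+O(|U|^{N+1})$, where $\mathcal N_N$ is the sum of the Taylor terms of degrees $2,\dots,N$.

Let $m_T=1_{[T,\infty)}m$ and $v^\sharp(\tau)=\sum_{j\in\mathbb Z}\langle j\rangle^{-3}\|v\|_{L^4(\tau+j,\tau+j+1)}$. Set
$$\rho(\tau)=\sum_{j\in\mathbb Z}\langle j\rangle^{-3}m_T(\tau+j)+\langle\tau-T\rangle^{-1},\qquad \varepsilon=e^\sharp+(k(D)p)^\sharp .$$
We write $v=\mathcal O(\lambda)$ if $|v(t)|\le C\langle t\rangle^C\lambda(\tau)$ for all real $t$.

Over a unit step starting at $\tau+j\ge T$, the frequency $\omega(|q|^2)$ changes by at most $Cm(\tau+j)$. Summing over steps gives
$$|u(t)|\lesssim\langle t\rangle\sum_{|j|\le|t|+1}m_T(\tau+j)\qquad\text{if }\tau+\lfloor t\rfloor\ge T .$$
For the remaining $t$ we have $|u|\lesssim1\lesssim\langle t\rangle/\langle\tau-T\rangle$. Hence $U=\mathcal O(\rho)$. In particular,
$$p(\tau)=q(\tau)\,[\chi(\omega+D)u](0)=O(\rho).$$

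Since $e_0\in H^{1/4}$, Sobolev's inequality on unit intervals shows that $e^\sharp\in L^2(T,\infty)$ and $e^\sharp\to0$. The kernel of $k(D)$ is integrable. So there is $T_1$, depending on the solution, with $\rho+\varepsilon\lesssim\delta$ on $[T_1,\infty)$. In Steps 3 and 4 we take $\tau\ge T_1$.

### Step 3: expansion

The tempered solutions of $L_s(D)Y=0$ are spanned by
$$Y_1=(i,-i),\qquad Y_2=(1+4i\kappa\omega t,\ 1-4i\kappa\omega t),$$
together with, in case (II),
$$Y_3=(1,B_1)e^{-i\mu t},\qquad Y_4=(B_1,1)e^{i\mu t}.$$

We construct a right inverse $\mathcal G$ of $L_s(D)$. By a partition of unity, $L_s^{-1}$ is a smooth symbol of order $-\frac12$ plus terms $\varphi_j(\nu)(\nu-\nu_j)^{-d_j}$. Here $\nu_j$ is a real zero of $\det L_s$ of order $d_j$, and $\varphi_j\in C_c^\infty$ is matrix-valued. Interpret $(D-\nu_j)^{-1}v$ as $i\int_0^te^{i\nu_j(t-t')}v(t')\,dt'$.

The smooth part has a rapidly decaying kernel with an $O(|t|^{-1/2})$ singularity, which lies in $L^{4/3}$. Thus, uniformly in $s$, $\mathcal G$ preserves the classes $\mathcal O(\lambda)$, and $\mathcal G(b,\bar b)=\mathcal O(\varepsilon)$.

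By (10), there is $Y=\sum c_jY_j$ with $|c|\lesssim\rho+\varepsilon$ such that
$$U=Y+\mathcal G\mathcal N_N(U)+\mathcal O(\rho^{N+1}+\varepsilon).$$
Let $U_1=Y$. For $n\ge2$ let $U_n$ be the part of $\mathcal G\mathcal N_N(U_1+\dots+U_{n-1})$ that is homogeneous of degree $n$ in $c$. Then $U_n=\mathcal O((\rho+\varepsilon)^n)$. Since $\mathcal N_N$ is at least quadratic, induction gives
$$U=U_1+\dots+U_n+\mathcal O(\rho^{n+1}+\varepsilon),\qquad 1\le n\le N.\tag{11}$$
Consequently,
$$\mathcal N(U)=\mathcal N_N(U_1+\dots+U_N)+\mathcal O(\rho^{N+1}+\delta\varepsilon).\tag{12}$$

Away from the frequencies $0,\pm\mu$, the operator $\mathcal G$ acts as $L_s^{-1}$. So $U_n$ has spectrum in $\{j\mu:|j|\le n\}$. In case (II), its component at $-n\mu$ comes only from the components of the $U_j$ at $-j\mu$. It therefore obeys the recursion (9), and equals $c_3^n(A_n,B_n)e^{-in\mu t}$.

### Step 4: two pointwise inequalities

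We claim that, for some $v_0\in L^2(\mathbb R)$,
$$m^N\lesssim\rho^{N+1}+\varepsilon+|v_0|,\tag{13}$$
$$\big|p+(H_{s_0}^{11}k)(D)p\big|\lesssim\rho^{N+1}+\delta\varepsilon+e^\sharp .\tag{14}$$

For (13), note that $U(0)=0$ and $U=Y+\mathcal O(\rho^2+\varepsilon)$. The vectors $Y_1(0),Y_2(0)$ are independent. In case (I) this gives $|c|\lesssim\rho^2+\varepsilon$, and (13) follows with $v_0=0$.

In case (II), the two components of $U$ are conjugate, so $|c_4-\bar c_3|\lesssim\rho^2+\varepsilon$. Together with $U(0)=0$, this gives
$$m\lesssim|c_3|+\rho^2+\varepsilon .$$
Choose $\varphi\in C_c^\infty(-\infty,0)$ equal to $1$ near $\omega-N\mu$ and to $0$ near the other points of $\omega+\mu\mathbb Z$, for all $s$ near $s_0$. By (4) and Lemma 2.1,
$$v_0:=\varphi(D)q=(\varphi/\ell)(D)(f^-+e_0)\in L^2 .$$
On the other hand, (11) gives
$$v_0(\tau)=q(\tau)[\varphi(\omega+D)u](0)=q(\tau)A_Nc_3^N+O(\rho^{N+1}+\varepsilon).$$
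By continuity $|A_N|\gtrsim1$ for $s$ near $s_0$. This proves (13).

For (14), apply $H_s(\omega+D)$ to (10), take the first component at $t=0$, and multiply by $q(\tau)$. The left side becomes $p(\tau)$. The terms on the right are as follows.

- The main term of (12) has spectrum in $\mu\mathbb Z$ and is annihilated.
- The terms containing $e$ are $O(e^\sharp)$.
- The part of $\bar b$ containing $k(D)p$ has positive spectrum and is annihilated.
- The corresponding part of $b$ gives $-(H_s^{11}k)(D)p(\tau)$. Replacing $s$ by $s_0$ here costs $O(\delta\varepsilon)$.

This proves (14).

### Step 5: integration in time

For $R\ge1$ let $w_R(\tau)=(1+\max(\tau,0)/R)^{-1}$ and $\|v\|_{(R)}=\|w_Rv\|_{L^2(T,\infty)}$. This norm is finite for bounded $v$. We have
$$\frac{w_R(\tau)}{w_R(\tau-t)}\le1+\max(-t,0),\qquad\Big|\frac{w_R(\tau)}{w_R(\tau-t)}-1\Big|\le\frac{|t|}R .\tag{15}$$

The symbols $k$ and $H^{11}_{s_0}k$ belong to $\ell\cdot C_c^\infty$. Their kernels are therefore $O(\langle t\rangle^{-3/2})$ for $t>0$ and decay rapidly for $t<0$.

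Split $p$ at time $T$. Since $q_0\in L^4$, we have $1_{t<T}\,p\in L^4$. By Hölder's inequality, this part contributes at most $C_\psi\langle\tau-T\rangle^{-3/4}\in L^2(T,\infty)$ to either convolution and to $\varepsilon$.

For $1_{t\ge T}\,p$, use (15) and Young's inequality. Commuting $w_R$ past either convolution produces an error dominated by a kernel whose $L^1$ norm tends to $0$ as $R\to\infty$. With Plancherel's theorem and our choice of $\eta$, we get, for large $R$,
$$\|(H_{s_0}^{11}k)(D)p\|_{(R)}\le\tfrac12\|p\|_{(R)}+C_\psi,\qquad\|\varepsilon\|_{(R)}\le C\|p\|_{(R)}+C_\psi .$$
Jensen's inequality and (15) also give $\|\rho^N\|_{(R)}\le C\|m^N\|_{(R)}+C_\psi$.

Put $x_R=\|m^N\|_{(R)}$ and $y_R=\|p\|_{(R)}$. The interval $[T,T_1]$ contributes at most $C_\psi$. So (13) and (14) give
$$x_R\le C\delta x_R+Cy_R+C_\psi,\qquad y_R\le\tfrac12y_R+C\delta(x_R+y_R)+C_\psi .$$
For small $\delta$, both quantities are bounded independently of $R$. Hence
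$$m\in L^{2N}(T,\infty),\qquad p\in L^2(0,\infty).\tag{16}$$
As $m$ is uniformly continuous, $m\to0$. So every limit trace is solitary. Since $\kappa\ne1$ near $s_0$, Lemma 2.3 gives (2).

### Step 6: no mass escapes to zero frequency

Let $\mathcal Sv(\xi)=\int\sin(\xi|x|)v(x)\,dx$ for $\xi>0$. Equation (1) gives $i\partial_t\mathcal S\psi=\xi^2\mathcal S\psi-2\xi q$, so
$$e^{it\xi^2}\mathcal S\psi(\xi,t)=\mathcal S\psi_0(\xi)+2i\xi\int_0^te^{i\tau\xi^2}q(\tau)\,d\tau .$$
Write $q=p+(q-p)$. By (16) and Plancherel's theorem, the term containing $p$ has norm $O(c^{1/2})$ in $L^2(0,c)$, uniformly in $t$. For small $\xi$, the bounded function $e^{i\tau\xi^2}(q-p)$ has no spectrum in a fixed neighbourhood of $0$. Its primitive is therefore uniformly bounded. Thus
$$\lim_{c\to0}\ \sup_{t\ge0}\|\mathcal S\psi(t)\|_{L^2(0,c)}=0.\tag{17}$$

The remainder $r$ is even and bounded in $L^2$, and
$$\xi\,\mathcal Sr=2r(0,t)+2\int_0^\infty\cos(\xi x)\,r_x\,dx .$$
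By (2), $\mathcal Sr\to0$ in $L^2(c,\infty)$ for each $c>0$. Parseval's identity for the sine transform and (17) give $\langle\psi,r\rangle\to0$.

Likewise $\hat r\to0$ in $L^2(|\xi|>c)$, so $\langle e^{i\theta}\Phi_{s_+}+e^{it\Delta}\phi_+,r\rangle\to0$. Subtracting gives $\|r\|_2^2\to0$. $\blacksquare$

## 6. Proofs of Theorems A and B

**End of the proof of Theorem A.** Under the last hypothesis, $s_+$ is nondegenerate by Lemma 4.1. We know that $|q|^2\to s_+$. Also $m\to0$, since all limit traces are solitary. Apply Proposition 5.1. $\blacksquare$

**Proof of Theorem B.** We first prove orbital stability directly. Put $s(t)=|q(t)|^2$. The inequality $|v(0)|^2\le\|v\|_2\|v'\|_2$ gives
$$E\ge W_M(s(t)),\qquad W_M(s)=s^2/M-\mathcal A(s).$$
Let $M_0=2s_0/a(s_0)$ and $E_0$ be the mass and energy of $\Phi_{s_0}$. Then
$$W_{M_0}(s_0)=E_0,\qquad W_{M_0}'(s_0)=0,\qquad W_{M_0}''(s_0)=\frac{a(s_0)}{s_0}(1-\kappa(s_0))>0 .$$
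By continuity in $t$, it follows that $\sup_t|s(t)-s_0|\to0$ as $\psi_0\to\Phi_{s_0}$ in $H^1$.

Let $\omega_0=\omega(s_0)$ and $v=\psi-qe^{-\sqrt{\omega_0}|x|}$. Since $v$ vanishes at $x=0$,
$$\|v_x\|_2^2+\omega_0\|v\|_2^2=E+\omega_0M+\mathcal A(s(t))-2\sqrt{\omega_0}\,s(t).$$
The right side is uniformly small. So $\psi(t)$ stays close in $H^1$ to the orbit of $\Phi_{s_0}$.

In case 1, apply Theorem 3.1 and Lemma 2.3, noting that $\kappa\ne1$ near $s_0$.

In cases 2–4, $s_0$ is nondegenerate by Section 4. Suppose $\|\psi(\tau)-e^{i\vartheta}\Phi_{s_0}\|_{H^1}\le\epsilon$. By Duhamel's formula, $d(t)=|q(\tau+t)-\sqrt{s_0}\,e^{i\vartheta+i\omega_0t}|$ satisfies
$$d(t)\le C\epsilon+C\int_0^t(t-t')^{-1/2}d(t')\,dt' .$$
Hence $d\lesssim\epsilon$ on $[0,1]$. So $m$ is uniformly small, and Proposition 5.1 applies with $T=0$. $\blacksquare$

## 7. Proof of Theorem C

Costin, Costin, Lebowitz and Rokhlenko [12] found that *linear* time-periodic point potentials of Poisson-kernel form can have bound states. We construct such a state and then fit a nonlinearity to it.

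Let $d_n=2\sqrt{n+1}-2$. With $g_0=0$ and $g_1=1$, consider
$$(1+\lambda^2)g_n-\lambda(g_{n-1}+g_{n+1})=\beta g_n/d_n,\qquad n\ge1 .\tag{18}$$
The real unknowns are $\beta$ and $(g_n)_{n\ge2}$, with $\sum2^n|g_n|<\infty$.

At $\lambda=0$ a solution is $\beta=d_1$ and $g_n=0$ for $n\ge2$. The linearization there is diagonal, with entries $-1/d_1$ and $1-d_1/d_n$ for $n\ge2$, so it is invertible. The implicit function theorem gives a solution for small $\lambda>0$. It satisfies
$$\beta=d_1+O(\lambda^2),\qquad g_2=\frac{\lambda d_2}{d_2-d_1}+O(\lambda^2),\qquad\sum_{n\ge3}2^n|g_n|=O(\lambda^2).$$

Put $Q_0=-\lambda/\beta$ and $Q_n=g_n/d_n$ for $n\ge1$. Define
$$\psi(x,t)=\sum_{n\ge0}Q_ne^{i(n+1)t-\sqrt{n+1}\,|x|},\qquad Q(t)=\psi(0,t).$$
Then $i\psi_t=-\psi_{xx}-\delta_0\,\ell(D)Q$. Equation (18) and the choice of $Q_0$ say that $|1-\lambda e^{it}|^2(\ell(D)-2)Q=\beta Q$. That is,
$$\ell(D)Q=\Big(2+\frac\beta{1+\lambda^2-2\lambda\cos t}\Big)Q .$$

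The $Q_n$ are real and decay exponentially. Expanding in Chebyshev polynomials gives $|Q(t)|^2=Z(\cos t)$, where $Z$ is smooth on $[-1,1]$ and
$$Z(y)=\frac1{d_1^2}+\frac{2\lambda}{d_1}\Big(\frac1{d_2-d_1}-\frac1{d_1}\Big)y+O_{C^1}(\lambda^2).$$
Since $d_2-d_1<d_1$, for small $\lambda$ the map $Z$ is a diffeomorphism onto a compact interval in $(0,\infty)$. On that interval define
$$a(Z(y))=2+\frac\beta{1+\lambda^2-2\lambda y},$$
and extend $a$ to a function in $C_c^\infty(0,\infty)$. Then $\psi$ is a $2\pi$-periodic solution of (1), and $|\psi(0,t)|$ is not constant. So (2) fails. $\blacksquare$
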